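\documentclass{amsart}
\usepackage{amssymb}

\title{Colouring a Product of Graphs: an Application of $K_{\pm}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Conf}{Conf}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\claim}[2]{\par\medskip\noindent(#1)\quad{\itshape #2}\par\medskip}

\begin{document}

\maketitle

\section*{Introduction}

The product $\Gamma\times\Delta$ of two finite graphs has pairs of vertices for its vertices, two pairs being adjacent when they are adjacent in both coordinates. A colouring of either factor colours the product, and Hedetniemi~\cite{Hed} conjectured in 1966 that one can never do better. Poljak and R\"odl~\cite{PR} measured the possible saving by the function
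\[
f(n)=\min\{\chi(\Gamma\times\Delta):\ \chi(\Gamma)\ge n,\ \chi(\Delta)\ge n\},
\]
where $\chi$ is the chromatic number. The conjecture says that $f(n)=n$.

Shitov~\cite{Sh} found a counterexample in 2019, and attention then turned to the rate of growth of $f$. Tardif and Zhu~\cite{TZ} showed that $n-f(n)$ is unbounded, He and Wigderson~\cite{HW} that it is eventually at least a fixed fraction of $n$, and Zhu~\cite{Zhu} that $f(n)\le(\frac12+o(1))n$. This last is the best bound known to us, and it leaves open whether $f$ grows linearly. We shall show that it does not, and that in fact
\begin{equation}
f(n)\le(1+o(1))(\log_2n)^2. \tag{1.1}
\end{equation}
Whether $f$ is unbounded is a further question, which we do not settle.

Our graphs come from topology. For a finite complex $X$ with a free involution, the index $\ind X$ is the least $s$ for which there is an equivariant map from $X$ to the antipodal sphere $S^s$. Matsushita~\cite{Mat} and Wrochna~\cite{Wr} showed that Hedetniemi's conjecture would imply
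\[
\ind(X\times Y)=\min(\ind X,\ind Y)
\]
for the diagonal involution. This equality, the topological Hedetniemi conjecture, is not contradicted by Shitov's example. We shall disprove it in the following strong form, from which (1.1) is easily deduced.

\claim{1.2}{For every $n\ge2$ there are finite complexes $X,Y$ with free involutions such that
\[
\ind X\ge n,\qquad\ind Y\ge n,\qquad\ind(X\times Y)=O(\log^2n).
\]}

The usual lower bound for the index is the height of the first Stiefel--Whitney class of the double covering. It cannot serve for both factors, because the height of a product is the smaller of the two heights~\cite{DKV}. We use it for $Y$. For $X$ we use the theory $K_\pm$ of Atiyah and Hopkins~\cite{AH}, which is equivariant $K$-theory twisted by the sign representation. In $K_\pm$ the Euler class of a complex sign line acts as multiplication by $2$. It is therefore possible for an Euler class to be divisible by a large power of $2$, and so invisible mod $2$, while its powers survive for a very long time. We shall build $X$ with such a divisibility, not merely in $K$-theory but in stable cohomotopy. On $Y$ the Euler class will be \emph{annihilated} by the same power of $2$. On the product the two properties together make a low power of the Euler class vanish.

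Euler classes in $K$-theory and in stable cohomotopy have long been used in problems of Borsuk--Ulam type; see Stolz~\cite{St}, where the index far exceeds the height, and also~\cite{CJ}. To pass between stable and unstable statements we rely on Goodwillie's calculus~\cite{Go} and on computations of Arone~\cite{Ar} and of Arone and Mahowald~\cite{AM}.

\section*{2. The Euler class}

We write $G$ for the group of order $2$. By a \emph{free complex} we mean a double covering of a finite CW-complex, with its deck involution. All representations $V$ of $G$, including $\C^t$, will carry the involution $-1$, and the real line with this involution is denoted by $R^{1,0}$. The unit sphere of $V$ is $S(V)$, and $S^V$ is the one-point compactification, based at $\infty$.

Actions of $G$ are understood in the Borel sense: an equivariant map of spaces or spectra is an equivalence if it is one on forgetting the action. For a free complex $A$ we have the twisted stable cohomotopy groups
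\[
\pi^V(A)=[\Sigma^\infty A_+,\Sigma^\infty S^V]^G,
\]
with products $\pi^V\otimes\pi^W\to\pi^{V\oplus W}$. The constant map to the origin of $R^{1,0}$ defines the \emph{Euler class} $a$. The constant map to the origin of $\C^t$ is then $a^{2t}$.

Next we recall from~\cite{AH} the definition
\[
K_\pm^i(A)=K_G^{i+1}(A\times R^{1,0}),\qquad i\in\Z/2,
\]
where $A$ is a compact $G$-space and supports are compact. This is a module over $K_G^*(A)$, it has Thom isomorphisms for complex representations, and it forms an exact triangle with the forgetful map $K_G^*(A)\to K^*(A)$. Let $\rho$ be the sign character. If the involution on $A$ is trivial, the triangle identifies $K_\pm^*(A)$ with $(1-\rho)K^{*+1}(A)$. In that case, therefore,
\begin{equation}
K_\pm^i(A)\cong K^{i+1}(A),\qquad\text{with $\rho$ acting as $-1$}. \tag{2.1}
\end{equation}
If on the other hand the involution is free, then
\begin{equation}
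K_\pm^1(A)=[\Sigma^\infty A_+\wedge S^{R^{1,0}},K]^G, \tag{2.2}
\end{equation}
where $G$ acts trivially on the spectrum $K$.

By (2.1), $K_\pm^0$ of a point is zero and $K_\pm^1$ of a point is infinite cyclic. Let $\eps$ be the generator, and $\eps_A$ its pull-back to $A$. The Thom class of $\C^t$ restricts at the origin to $(1-\rho)^t$, which consequently vanishes on $S(\C^t)$. Since $(1-\rho)^t\eps=2^t\eps$ we obtain
\begin{equation}
\ind A\le2t-1\quad\Longrightarrow\quad2^t\eps_A=0. \tag{2.3}
\end{equation}

The proof of (1.2) has three parts, which will occupy Sections 3 to 6.

\claim{2.4}{For every $i\ge0$ there is a free complex $Y_i$, of dimension and index $2^i-1$, on which $2^{i+1}a=0$.}

\claim{2.5}{Let $j\ge1$ and $r\ge2$, and put $c=\lceil2\log_2(4r)\rceil+3$ and $q=j+4c+2$. There is a free complex $X$, of dimension at most $4qr+2q$, such that $a^{2q}$ is divisible by $2^j$ in $\pi^{\C^q}(X)$, while $2^{r-1}\eps_X\ne0$.}

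\claim{2.6}{Let $A$ be a free complex of dimension at most $2^m$ on which $a^{2p}=0$, where $p\ge2$. Then $\ind A<2p(m+2)$.}

Granting these, let $n\ge2$. Take $Y=Y_i$ with $i=\lceil\log_2(n+1)\rceil$, and take $X$ from (2.5) with $j=i+1$ and $r=n$. Then $\ind Y\ge n$, and $\ind X\ge2n-2\ge n$ by (2.3). Writing $a^{2q}=2^jz$ on $X$, we find on $X\times Y$ that
\[
a^{2q+2}=z\cdot(2^ja)\cdot a=0.
\]
Here $q=O(\log n)$ and $\dim(X\times Y)=O(n\log n)$. Hence (2.6) gives $\ind(X\times Y)=O(\log^2n)$, which is (1.2).

\section*{3. The first factor}

The space $Y$ comes from the geometric construction underlying the first Kudo--Araki homology operation. For a closed manifold $Y$ with free involution put
\[
Y'=(S^1\times Y\times Y)/\bigl((u,y,y')\sim(-u,y',y)\bigr).
\]
We let $G$ act diagonally on $Y\times Y$ and trivially on $S^1$. This action on $Y'$ is free. Starting from $Y_0=S^0$ and putting $Y_{i+1}=Y_i'$, we get closed manifolds of dimension $2^i-1$.

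Let $\omega$ denote the first Stiefel--Whitney class of a double covering, and $L$ the associated real line bundle. Suppose that $\dim Y=h$ and $\omega^h[Y/G]=1$. We shall show that
\begin{equation}
\omega^{2h+1}[Y'/G]=1. \tag{3.1}
\end{equation}
For dimensional reasons there is an equivariant map $Y\to S^h$, and by hypothesis its degree mod $2$ is $1$. The same is then true of the induced map $Y'\to(S^h)'$, so we may assume that $Y=S^h$.

In this case $y+y'$ is a section of $(h+1)L$ over $Y'/G$. It vanishes exactly on the submanifold $E$ given by $y'=-y$, and its derivative maps the normal bundle of $E$ isomorphically onto $y^\perp$. The cokernel is the line spanned by $y$. As a section of $(h+1)L$, the vector $y$ is invariant under $G$ and changes sign when $u$ is replaced by $-u$. So the cokernel is pulled back from the M\"obius bundle on $\R P^1=S^1/\pm1$, whose Stiefel--Whitney class we call $b$. The excess intersection formula now gives
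\[
\omega^{2h+1}[Y'/G]=b\,\omega^h[E].
\]
But $E$ fibres over $\R P^1$ with fibre $\R P^h$, on which $\omega$ is the usual class. Hence the right side is $1$, proving (3.1). By induction $\ind Y_i=2^i-1$.

We turn to the order of $a$. On $Y_0$ we have $a=0$. Assume that $2^{i+1}a=0$ on $Y_i$, and consider the equivariant double covering
\[
\varphi:S^1\times Y_i\times Y_i\to Y_{i+1}.
\]
Its total space maps equivariantly to $Y_i$, so $\varphi^*(2^{i+1}a)=0$. Applying the transfer we get
\[
\varphi_!(1)\cdot2^{i+1}a=0.
\]
The covering is pulled back from $\R P^1$, whose stable cohomotopy in degree zero is $\Z\oplus\Z/2$. Thus $\varphi_!(1)=2+\xi$ with $2\xi=0$, and it follows that $2^{i+2}a=0$ on $Y_{i+1}$. This establishes (2.4).

\section*{4. Killing a cohomotopy class}

To construct $X$ we shall impose an equation in stable cohomotopy by passing to a homotopy fibre. If the fibre were a sphere, the Gysin sequence would tell us exactly what is lost in $K_\pm$. It will in fact be a double loop space, and our purpose in this section is to show that not much more is lost.

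We begin with the facts we need from calculus. Let $\mathcal C$ be the homotopy theory either of finite complexes $Z$, without base point, or of finite complexes $Z$ equipped with a map $\gamma:S^1\to Z$. In both cases the pointed objects of $\mathcal C$ are the based finite complexes. Write $\widetilde Z$ for the fibre of the map from $\Sigma^\infty Z_+$ to the sphere spectrum $\Sph$. The following results are Goodwillie's~\cite{Go}; for the generality used here see~\cite[\S6.1]{Lu}.

\begin{enumerate}
\item[(a)] A homotopy functor $F$ from $\mathcal C$ to spaces or spectra has a natural tower of polynomial approximations $P_wF$, compatible with restriction to based complexes. For values in spectra, the fibre $D_wF$ of $P_wF\to P_{w-1}F$ is homogeneous of degree $w$.
\item[(b)] A homogeneous functor of degree $w\ge1$ from $\mathcal C$ to spectra is determined by its restriction to based complexes. It has the form $(C\wedge\widetilde Z^{\wedge w})_{h\Sigma_w}$ for a spectrum $C$ with $\Sigma_w$-action. Homogeneous functors to based spaces are obtained from these by applying $\Omega^\infty$.
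\item[(c)] If $F$ has values in spaces and takes the point to a contractible space, then $P_wF$ is the homotopy fibre of a natural map $P_{w-1}F\to R_w$, where $R_w$ is a homogeneous functor of degree $w$ to based spaces.
\end{enumerate}

Now let $F(Z,\gamma)$ be $\Sigma^\infty_+$ of the space of extensions of $\gamma$ over the disc. On based complexes this is $\Sigma^\infty_+\Omega^2Z$. Its tower is known~\cite{Ar,AK}: it converges when $Z$ is $2$-connected, $P_0F=\Sph$, and
\begin{equation}
D_wF=\Conf_w(\C)_+\wedge_{\Sigma_w}(\Sigma^{-2}\widetilde Z)^{\wedge w}, \tag{4.1}
\end{equation}
where $\Conf_w$ is the ordered configuration space. By (b), formula (4.1) holds on the whole of $\mathcal C$. In particular the layers do not depend on $\gamma$. The first connecting map
\begin{equation}
\Sph=P_0F\to\Sigma D_1F=\Sigma^{-1}\widetilde Z \tag{4.2}
\end{equation}
is natural, and so is determined by its value on the initial object $Z=S^1$. It is therefore a fixed integer multiple of the stable class of $\gamma$.

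We take $Z=S^1\wedge S^V$ with $V=\C^q$. Over a configuration $(u_1,\dots,u_w)$ the Vandermonde map
\[
(v_1,\dots,v_w)\mapsto\Bigl(\sum_iu_i^lv_i\Bigr)_{0\le l<w}
\]
is an automorphism of $V^w$. It commutes with $G$, and is unchanged when the pairs $(u_i,v_i)$ are permuted. This device, taken from~\cite{CMM}, turns (4.1) into an equivariant equivalence
\begin{equation}
D_wF\simeq S^{V^w}\wedge M_w,\qquad M_w=\Conf_w(\C)_+\wedge_{\Sigma_w}(\Sph^{-1})^{\wedge w}. \tag{4.3}
\end{equation}
Here $M_w$ is a finite spectrum with \emph{trivial} $G$-action and no cells below dimension $-w$.

Let $k$ denote connective complex $K$-theory localized at $2$. We need the following estimate.

\claim{4.4}{If $w\ge2$ and $c\ge2\log_2w+3$ is an integer, then $2^c$ times the identity of $k\wedge M_w$ is null-homotopic.}

The spectrum $\Sigma^{2qw}M_w$ is the $w$th Snaith summand of $\Omega^2S^{2q+1}$. So by~\cite{Co} the mod $2$ homology of $M_w$ is the part of weight $w$ in
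\[
\F_2[\xi_0,\xi_1,\dots],
\]
where $\xi_i$ has weight $2^i$ and, after our shift, degree $-1$. The Nishida relations give $Sq^1_*\xi_i=\xi_{i-1}^2$ and $Sq^2_*\xi_i=0$. Hence the Milnor primitives act as the derivations
\[
Q_0\xi_i=\xi_{i-1}^2,\qquad Q_1\xi_i=\xi_{i-2}^4,
\]
where terms with negative index are zero. Both are Koszul differentials for regular sequences. The $Q_0$-homology is spanned by $1$ and $\xi_0$, and so vanishes in weight $w$. The $Q_1$-homology is
\[
\F_2[\xi_0,\xi_1,\xi_2^2,\xi_3^2,\dots]/(\xi_0^4,\xi_1^4,\xi_2^4,\dots),
\]
and in weight $w$ this lies between degrees $-3(\log_2w+1)$ and $-1$. Put $\ell=3\log_2w+2$ and $H=H^*(M_w\wedge M_w^\vee;\F_2)$, where $M_w^\vee$ is the Spanier--Whitehead dual. By the K\"unneth formula $H$ has no $Q_0$-homology, and no $Q_1$-homology below degree $-\ell$.

The exterior algebra $\mathcal E$ on $Q_0,Q_1$ is self-injective, so $H$ is the sum of a free module and a module $H'$ on which $Q_0Q_1=0$. Suppose that $H'\ne0$, and let $x$ be a non-zero element of its lowest degree $b$. Then $Q_0x\ne0$, since there is no $Q_0$-homology. This element is a $Q_1$-cycle, and its degree is too low for it to be a $Q_1$-boundary. Hence $b+1\ge-\ell$. As $H'$ is free over the exterior algebra on $Q_0$, we have
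\[
\mathrm{Ext}^{s,t}_{\mathcal E}(H',\F_2)=\mathrm{Ext}^{s,t}_{\mathcal E/(Q_0)}(H'/Q_0H',\F_2),
\]
which is zero for $t<b+3s$. Thus $\mathrm{Ext}^{s,s}_{\mathcal E}(H,\F_2)=0$ when $2s>\ell+1$. These groups form the zero stem of the Adams spectral sequence for the finite group $\pi_0(k\wedge M_w\wedge M_w^\vee)$. That group therefore has at most $(\ell+3)/2\le c$ non-zero filtration quotients, and is killed by $2^c$. Since it is the group of $k$-module endomorphisms of $k\wedge M_w$, we have proved (4.4).

We can now give our substitute for the Gysin sequence. Let $B$ be a free complex of dimension $d$, and let
\[
\gamma:B\to\Omega(S^1\wedge S^V)
\]
be an equivariant map. It has a stable class $[\gamma]\in\pi^V(B)$. Pulling back the Thom class of $V$ by $[\gamma]$ we get an element $e(\gamma)\in K_G^0(B)$.

\claim{4.5}{Let $w\ge2$ and $c$ be integers with $w(2q-1)>d$ and $c\ge2\log_2w+3$. There is a free complex $X$ of dimension less than $d+2q$, and an equivariant map $X\to B$, such that $[\gamma]$ vanishes on $X$ and every $\alpha\in K_\pm^1(B)$ which vanishes on $X$ satisfies
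\[
2^{cw}\alpha\in e(\gamma)\cdot K_\pm^1(B)_{(2)}.
\]}

Let $X_\infty$ be the homotopy fibre of $\gamma$, replaced by an equivalent free $G$-CW-complex. Certainly $[\gamma]$ vanishes on it. The fibre of $X_\infty$ over $b\in B$ is the space of extensions of the loop $\gamma(b)$ over the disc. Apply the tower of $F$ to this equivariant family of objects of $\mathcal C$, and take the homotopy colimit over $B$. We obtain a tower of spectra with $G$-action
\[
\Sigma^\infty X_{\infty+}\to T_w\to\dots\to T_1\to T_0=\Sigma^\infty B_+,
\]
in which, by (4.3), the fibre of $T_i\to T_{i-1}$ is $B_+\wedge S^{V^i}\wedge M_i$. In particular there is a cofibre sequence
\begin{equation}
T_1\to\Sigma^\infty B_+\to\Sigma^\infty B_+\wedge S^V, \tag{4.6}
\end{equation}
and $T_1$ is built from finitely many free cells of dimension at most $d+2q-1$. By (4.2) the second map in (4.6) is given fibrewise by an integer multiple of $[\gamma]$.

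The fibre of $k\wedge T_w\to k\wedge T_1$ is an iterated extension of $w-1$ spectra. By (4.4) each of them is killed equivariantly by $2^c$, so the fibre is killed by $2^{cw}$. Hence $2^{cw}$ times the unit map $T_1\to k\wedge T_1$ lifts to an equivariant map $T_1\to k\wedge T_w$.

Each individual loop $\gamma(b)$ is null-homotopic, so over each point of $B$ our tower is the convergent tower of $\Sigma^\infty_+\Omega^2S^{2q+1}$. It follows that the fibre of $\Sigma^\infty X_{\infty+}\to T_w$ has no homotopy below degree $(w+1)(2q-1)$. This exceeds $d+2q-1$, and $k$ is connective, so our map lifts further to $k\wedge X_{\infty+}$. For the same reason it factors through the skeleton of dimension $d+2q-1$, and then by compactness through a finite invariant subcomplex $X$. We have thus found equivariant maps
\[
T_1\to k\wedge X_+\to k\wedge B_+
\]
whose composite is $2^{cw}$ times the natural one.

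Represent $\alpha$ as in (2.2), and extend it $k$-linearly to a map
\[
k\wedge B_+\wedge S^{R^{1,0}}\to K_{(2)}.
\]
If $\alpha$ vanishes on $X$ we see that $2^{cw}\alpha$ vanishes, after localization, on $T_1$. By (4.6) it then comes from $B_+\wedge S^V$, and by the Thom isomorphism it is a multiple of $e(\gamma)$. This completes the proof of (4.5).

\section*{5. The second factor}

Let $j,r,c,q$ be as in (2.5). Put $N=2^j$ and $V=\C^q$, and take
\[
A=(S^V)^r,\qquad B=A\times S(\C^{qr}).
\]
Then $B$ is a free complex of dimension $d=4qr-1$. A point $v\in S^V$ defines a loop $\lambda_v:t\mapsto t\wedge v$ in $S^1\wedge S^V$. Concatenating loops, we define an equivariant map on $A$, and hence on $B$, by
\[
\gamma(v_1,\dots,v_r)=\lambda_{v_1}^N\cdots\lambda_{v_r}^N\,\lambda_0^{-1}.
\]
If $z_i\in\pi^V(B)$ is the class of the $i$th projection, then
\begin{equation}
[\gamma]=N(z_1+\dots+z_r)-a^{2q}. \tag{5.1}
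\end{equation}
The hypotheses of (4.5) hold with $w=4r$, and we let $X$ be the resulting complex. It has the required dimension, and (5.1) shows that $a^{2q}$ is divisible by $N$ on $X$. It remains to estimate the order of $\eps_X$.

Although the involution on $B$ is free, that on $A$ has fixed points, and these allow us to compute. Let $y_i\in K_G^0(A)$ be the Thom class of the $i$th factor. By the Thom isomorphism $K_\pm^0(A)=0$, while $K_\pm^1(A)$ is free abelian on the elements
\[
\Bigl(\prod_{i\in I}y_i\Bigr)\eps_A,\qquad I\subset\{1,\dots,r\}.
\]
The fixed set is the cube $\{0,\infty\}^r$, and by (2.1) its group $K_\pm^1$ consists of the integer-valued functions on the cube. Let $x_i$ be the function equal to $1$ where $v_i=0$ and to $0$ where $v_i=\infty$. On restriction $\eps_A$ becomes the constant $1$, and $y_i$ acts as multiplication by $2^qx_i$. Restriction is therefore injective, and identifies $K_\pm^1(A)$ with the ring of functions
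\begin{equation}
\Lambda=\bigoplus_I\ \Z\cdot2^{q|I|}\prod_{i\in I}x_i. \tag{5.2}
\end{equation}
The Gysin sequence of $B\to A$ gives $K_\pm^1(B)=\Lambda/2^{qr}\Lambda$. By (5.1), $e(\gamma)$ acts on this as multiplication by
\[
e=2^q(N|x|-1),\qquad|x|=x_1+\dots+x_r.
\]

Suppose that $2^{r-1}\eps_X=0$, and put $s=r-1+4cr$. Since $s<qr$, we deduce from (4.5) that
\[
2^s\in e\Lambda_{(2)}+2^{s+1}\Lambda_{(2)}.
\]
The ring $\Lambda_{(2)}$ is finite over $\Z_{(2)}$, so every element of $1+2\Lambda_{(2)}$ is a unit. Hence $2^s\in e\Lambda_{(2)}$. In other words the function
\[
\frac{2^{s-q}}{N|x|-1}
\]
belongs to $\Lambda_{(2)}$.

We now examine the top coefficient in its multilinear expansion, as is done for the subset-sum equation in proof complexity~\cite{FSTW}. For a function $g(|x|)$ the coefficient of $x_1\cdots x_r$ is the $r$th difference of $g$ at $0$. In our case this is
\[
2^{s-q}\sum_{t=0}^r(-1)^{r-t}\binom rt\frac1{Nt-1}
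=\frac{2^{s-q}(-N)^r\,r!}{\prod_{t=0}^r(Nt-1)}.
\]
The denominator is odd, and $r!$ is not divisible by $2^r$. So the $2$-adic valuation of the coefficient is less than
\[
s+jr+r<(j+4c+2)r=qr.
\]
But according to (5.2) it must be at least $qr$. This contradiction shows that $2^{r-1}\eps_X\ne0$, and (2.5) is proved.

\section*{6. Construction of the map to a sphere}

The vanishing of the stable Euler class of $V$ produces an equivariant map $A\to S(V)$ when the dimension of $A$ is less than about twice that of $V$~\cite{CJ}. Our product $X\times Y$ lies far outside this range, and so there are higher obstructions. We shall see that each can be removed by adding one more copy of $V$, and that there are only logarithmically many of them.

Let $P_w$ now denote the tower of the identity functor on complexes without base point. Let $Z$ be a sphere of odd dimension at least $3$. Then the spaces $P_w(Z)$ are simply connected and $Z\to P_w(Z)$ is at least $(w+2)$-connected~\cite{Go}. Moreover Arone and Mahowald~\cite{AM} prove that
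\begin{equation}
P_w(Z)_{(2)}\to P_{w-1}(Z)_{(2)}\ \text{ is an equivalence unless $w=1,2,4,8,\dots$} \tag{6.1}
\end{equation}
The tower and its localization are functorial, so an involution on $Z$ acts on everything.

Let $A$ be as in (2.6) and put $V=\C^p$. Let $W$ be a sum of one or more copies of $V$, and suppose that we are given an equivariant map
\[
g:A\to P_{w-1}(S(W))_{(2)}.
\]
The unreduced suspension of $S(W)$ is $S^W$. So by (b) and (c) of Section 4, the sole obstruction to lifting $g$ to $P_w(S(W))_{(2)}$ is a class in $[\Sigma^\infty A_+,E(W)]^G$, where
\[
E(W)=\bigl(C\wedge(S^W)^{\wedge w}\bigr)_{h\Sigma_w}
\]
for a $2$-local spectrum $C$ with $\Sigma_w$-action, independent of $W$. The obstruction is natural for the inclusion $S(W)\subset S(W\oplus V)$. On $E$ this inclusion induces the smash product with $S^0\to(S^V)^{\wedge w}$, and the latter factors through the diagonal copy of $S^V$, on which $\Sigma_w$ acts trivially. The induced map is therefore a composite
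\[
E(W)\xrightarrow{\ 1\wedge a^{2p}\ }E(W)\wedge S^V\longrightarrow E(W\oplus V).
\]
Since $a^{2p}=0$ on $A$, the first arrow kills the obstruction. Thus $g$ gives rise to an equivariant map
\[
A\to P_w(S(W\oplus V))_{(2)}.
\]

We start from the map of $A$ to the point $P_0(S(V))$. We use the argument just given for $w=1,2,4,\dots,2^m$, and (6.1) for the values in between. The result is an equivariant map
\[
A\to P_{2^m}(S(W))_{(2)},\qquad W=V^{m+2}.
\]
As $A$ is free and $\dim A\le2^m$, this lifts to $S(W)_{(2)}$.

Finally we remove the localization. The sphere $S(W)$ has equivariant self-maps of every odd degree, obtained by joining an odd power map of the circle with an identity map. The telescope of the maps of degrees $3,5,7,\dots$ is an equivariant model of $S(W)_{(2)}$. Being compact, $A$ maps into a finite part of the telescope, and this retracts equivariantly onto its last copy of $S(W)$. Hence $\ind A<\dim W=2p(m+2)$. This proves (2.6), and with it (1.2).

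\section*{7. Relation to graphs}

The passage from (1.2) to graphs is essentially that of~\cite{Mat,Wr}, and goes back in spirit to Lov\'asz~\cite{Lo}. It is short, so we include it.

Up to equivariant homotopy equivalence we may take $X$ and $Y$ to be simplicial complexes with simplicial involutions $\tau$, subdivided as finely as we please. Let $\Gamma_X$ be the graph on the vertices of $X$ in which $u$ and $v$ are adjacent when $u$ and $\tau v$ lie in a common simplex. For a fine subdivision it has no loops.

Given a colouring $\kappa$ of $\Gamma_X$ with $m$ colours, send each vertex $u$ to
\[
e_{\kappa(u)}-e_{\kappa(\tau u)}\in\R^m
\]
and extend linearly. If $u,u'$ belong to the same simplex then $u$ is adjacent to $\tau u'$, so $\kappa(u)\ne\kappa(\tau u')$. No cancellation can therefore occur on a simplex. We get a nowhere vanishing equivariant map from $X$ to the hyperplane on which the coordinates sum to zero. Hence
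\begin{equation}
\chi(\Gamma_X)\ge\ind X+2, \tag{7.1}
\end{equation}
and likewise for $Y$.

In the other direction, let $g:X\times Y\to S^s$ be equivariant. Radial projection of the facets of a regular simplex covers $S^s$ by $s+2$ closed sets, each of diameter less than $2-\eta$ for some $\eta>0$. Colour a vertex of $\Gamma_X\times\Gamma_Y$ by one of the sets containing its image under $g$. If the subdivisions are fine enough, uniform continuity shows that the images of adjacent vertices are within $\eta$ of being antipodal. They therefore receive different colours, so that
\begin{equation}
\chi(\Gamma_X\times\Gamma_Y)\le\ind(X\times Y)+2. \tag{7.2}
\end{equation}
Combining (1.2), (7.1) and (7.2) we conclude that
\begin{equation}
f(n)=O(\log^2n). \tag{7.3}
\end{equation}

The constant can be removed by the arc construction used by Poljak and R\"odl~\cite{PR}. For a directed graph $D$, let $\delta D$ have the arcs of $D$ as vertices, with an arc from $(u,v)$ to each $(v,w)$. Then $\delta(D\times D')=\delta D\times\delta D'$, and by~\cite{HE}
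\[
\log_2\chi(D)\le\chi(\delta D)\le\min\Bigl\{m:\binom m{\lfloor m/2\rfloor}\ge\chi(D)\Bigr\}.
\]
By (7.3) there are graphs $\Gamma,\Delta$ of chromatic number at least $2^{2^n}$ whose product has chromatic number $O(4^n)$. Regard them as symmetric directed graphs, and put $D=\delta^2\Gamma$ and $D'=\delta^2\Delta$. Two applications of the inequalities above give
\begin{equation}
\chi(D)\ge n,\qquad\chi(D')\ge n,\qquad\chi(D\times D')\le(1+o(1))\log_2n. \tag{7.4}
\end{equation}
Thus for directed graphs the analogue of $f$ grows at most logarithmically.

The product of the undirected graphs underlying $D$ and $D'$ is the union of two graphs on the same vertices. One underlies $D\times D'$, and the other underlies the product of $D$ with the reverse of $D'$. Since $\Delta$ is symmetric, $D'$ is isomorphic to its reverse, so (7.4) applies to both. Colouring by pairs of colours we obtain
\[
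f(n)\le(1+o(1))(\log_2n)^2,
\]
as asserted in (1.1).

\begin{thebibliography}{99}

\bibitem{AK} S. T. Ahearn and N. J. Kuhn, \emph{Product and other fine structure in polynomial resolutions of mapping spaces}, Algebr. Geom. Topol. \textbf{2} (2002), 591--647.

\bibitem{Ar} G. Arone, \emph{A generalization of Snaith-type filtration}, Trans. Amer. Math. Soc. \textbf{351} (1999), 1123--1150.

\bibitem{AM} G. Arone and M. Mahowald, \emph{The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres}, Invent. Math. \textbf{135} (1999), 743--788.

\bibitem{AH} M. Atiyah and M. Hopkins, \emph{A variant of $K$-theory: $K_\pm$}, Topology, geometry and quantum field theory, London Math. Soc. Lecture Note Ser. 308, Cambridge Univ. Press, 2004.

\bibitem{Co} F. R. Cohen, \emph{The homology of $\mathcal C_{n+1}$-spaces, $n\ge0$}, The homology of iterated loop spaces, Lecture Notes in Math. 533, Springer, 1976.

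\bibitem{CMM} F. R. Cohen, M. Mahowald and R. J. Milgram, \emph{The stable decomposition for the double loop space of a sphere}, Proc. Sympos. Pure Math. 32, Amer. Math. Soc., 1978.

\bibitem{CJ} M. Crabb and I. James, \emph{Fibrewise homotopy theory}, Springer, 1998.

\bibitem{DKV} H. R. Daneshpajouh, R. Karasev and A. Volovikov, \emph{Hedetniemi's conjecture from the topological point of view}, J. Combin. Theory Ser. A \textbf{195} (2023).

\bibitem{FSTW} M. A. Forbes, A. Shpilka, I. Tzameret and A. Wigderson, \emph{Proof complexity lower bounds from algebraic circuit complexity}, Theory Comput. \textbf{17} (2021).

\bibitem{Go} T. G. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. \textbf{7} (2003), 645--711.

\bibitem{HE} C. C. Harner and R. C. Entringer, \emph{Arc colorings of digraphs}, J. Combin. Theory Ser. B \textbf{13} (1972), 219--225.

\bibitem{HW} X. He and Y. Wigderson, \emph{Hedetniemi's conjecture is asymptotically false}, J. Combin. Theory Ser. B \textbf{146} (2021), 485--494.

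\bibitem{Hed} S. Hedetniemi, \emph{Homomorphisms of graphs and automata}, Technical Report, University of Michigan, 1966.

\bibitem{Lo} L. Lov\'asz, \emph{Kneser's conjecture, chromatic number, and homotopy}, J. Combin. Theory Ser. A \textbf{25} (1978), 319--324.

\bibitem{Lu} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem{Mat} T. Matsushita, \emph{$\Z_2$-indices and Hedetniemi's conjecture}, Discrete Comput. Geom. \textbf{62} (2019), 662--673.

\bibitem{PR} S. Poljak and V. R\"odl, \emph{On the arc-chromatic number of a digraph}, J. Combin. Theory Ser. B \textbf{31} (1981), 190--198.

\bibitem{Sh} Y. Shitov, \emph{Counterexamples to Hedetniemi's conjecture}, Ann. of Math. \textbf{190} (2019), 663--667.

\bibitem{St} S. Stolz, \emph{The level of real projective spaces}, Comment. Math. Helv. \textbf{64} (1989), 661--674.

\bibitem{TZ} C. Tardif and X. Zhu, \emph{A note on Hedetniemi's conjecture, Stahl's conjecture and the Poljak--R\"odl function}, Electron. J. Combin. \textbf{26} (2019).

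\bibitem{Wr} M. Wrochna, \emph{On inverse powers of graphs and topological implications of Hedetniemi's conjecture}, J. Combin. Theory Ser. B \textbf{139} (2019), 267--295.

\bibitem{Zhu} X. Zhu, \emph{A note on the Poljak--R\"odl function}, Electron. J. Combin. \textbf{27} (2020).

\end{thebibliography}

\end{document}
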